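# Dividing chores: envy-free and efficient allocation is easy, equal-income equilibrium is hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** Competitive equilibrium with equal incomes (CEEI) is the standard route to an envy-free and Pareto-optimal division of divisible chores with additive costs. We determine the complexity of both problems, and the answers differ. An exactly envy-free and exactly Pareto-optimal allocation can be computed in polynomial time. It can also be made group fair, and hence in the core. Computing an exact CEEI is CLS-complete; the recent hardness results for chores markets required unequal incomes. Finally, envy-free and Pareto-optimal division itself becomes CLS-complete when agents have weights written in binary.

## 1. Introduction

There are $n\ge2$ agents and $m$ divisible items in unit supply. Agent $i$ has cost $d_i(y)=\sum_j d_{ij}y_j$ for a bundle $y\ge0$, and a weight $b_i>0$, with $\sum_i b_i=1$. All data are rational. Put $\kappa=1/\min_i b_i$. The standard case is that of equal weights, where $\kappa=n$.

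The items are *chores* if all $d_{ij}>0$. An *allocation* is a matrix $x\ge0$ with $\sum_i x_{ij}=1$ for every $j$. It is

- *Pareto optimal* (PO) if no allocation lowers some agent's cost without raising another's;
- *envy-free* (EF) if $d_i(x_i)/b_i\le d_i(x_k)/b_k$ for all $i,k$;
- a *competitive equilibrium* (CE) with prices $p$ if, for every $i$, $p\cdot x_i=b_i$ and $x_i$ minimizes $d_i$ among bundles earning at least $b_i$.

A CE with equal weights is a CEEI. For chores, a CE exists and is EF and PO [1,3]. This is the main reason for wanting to compute one.

### Previous results

**Exact algorithms.** An EF and PO allocation of chores was known to be computable in polynomial time when $n$ or $m$ is fixed [3,10], when costs take two values [11], and when the cost matrix has rank at most two [12]. The general case was open; see [11].

**Approximation.** An $\varepsilon$-approximate CEEI can be computed in time polynomial in the input length and $1/\varepsilon$ [2,4,5,6]. This gives only approximate envy-freeness. Chen, Jiang and So [6] stress that an approximate equilibrium can be far from every exact one. They give an algorithm that converges linearly to an exact CE, with instance-dependent constants.

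**Hardness.** Exact CE is in $\mathrm{PPAD}\cap\mathrm{PLS}=\mathrm{CLS}$ [4,8]. Liu, Ma, Tao, Yang and Zheng [13] and Kroer, Mehta and Nan [12] recently proved it CLS-complete. Both reductions use unequal earning requirements written in binary. They therefore do not settle CEEI, or EF and PO division.

### New results

Our algorithm achieves more than envy-freeness. Call $x$ **$K$-fair** if there are no vectors $\alpha,\beta\in\mathbb Z_{\ge0}^n$ with $1\le\sum_i\alpha_i=\sum_i\beta_i\le K$ and bundles $y_i\ge0$ such that
$$\sum_i\alpha_i\frac{y_i}{b_i}=\sum_k\beta_k\frac{x_k}{b_k}$$
and $d_i(y_i)\le d_i(x_i)$ whenever $\alpha_i>0$, with at least one of these inequalities strict.

The case $K=1$ is envy-freeness. For equal weights and $K=n^2$, take $\alpha=|T|\mathbf 1_S$ and $\beta=|S|\mathbf 1_T$. Then no group $S$ can improve by taking the bundle of a group $T$, scaled by $|S|/|T|$. This is *group fairness* [7]. The case $T=[n]$ says that $x$ is in the *core from equal division*.

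The algorithm also allows costs of both signs. Following [1], an instance is *negative* if no allocation has $d_i(x_i)\le0$ for all $i$. Every chores instance is negative. The other instances are those already handled by convex programming [1,2].

**Theorem 1.** Given a negative instance, an integer $K\ge1$ and a rational $\varepsilon_0>0$, one can compute an allocation that is

1. exactly PO;
2. exactly $K$-fair; and
3. an exact CE for earning requirements $b_i'$ with $|b_i'/b_i-1|\le\varepsilon_0$,

in time polynomial in the input length, $\kappa$, $K$ and $1/\varepsilon_0$. In particular, for chores with equal weights, an EF, PO and group-fair allocation can be computed in polynomial time.

**Theorem 2.** Computing an exact CEEI for chores is CLS-complete.

**Theorem 3.** Computing an EF and PO allocation of chores with weights written in binary is CLS-complete, even with only two distinct weights.

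Together with [12,13], these give the following classification.

| | Equal or polynomially bounded weights | Weights in binary |
|---|---|---|
| EF and PO | **Polynomial time** (Theorem 1) | **CLS-complete** (Theorem 3) |
| Exact CE | **CLS-complete** (Theorem 2) | CLS-complete [12,13] |

### Methods and credit

The algorithm uses the linear-programming step of the greedy Frank–Wolfe method [5] and the Nash-product potential [2,5]. The new ingredient is a small perturbation of each step toward the center of a cone of multipliers. With it, inverse-polynomial convergence already certifies exact fairness.

Theorem 2 uses the max–min folding idea of [13] and the encoding of difference constraints as a market from [12]. The obstacle to equal incomes is that auxiliary variables can no longer have negligible weight. We give every such variable a mirror image and cancel its weight with a second folding gadget placed between the two.

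Theorem 3 adds agents whose envy constraints force equilibrium. Tröbst and Vazirani [15] used this general strategy for matching markets.

## 2. Preliminaries

Products, quotients and powers of vectors are coordinatewise. For $w\ge0$ let
$$\Phi(w)=\sum_j\min_i w_id_{ij}=\min_x\sum_iw_id_i(x_i).$$

A vector $w>0$ *supports* a pair $(k,j)$ if $w_kd_{kj}=\min_iw_id_{ij}$. It supports an allocation $x$ if it supports every pair with $x_{kj}>0$. Equivalently, $\sum_iw_id_i(x_i)=\Phi(w)$.

A supported allocation is PO. With prices $p_j=\min_iw_id_{ij}$, it is also a CE for the earning requirements $w_id_i(x_i)$. Indeed, $w_id_i(y)\ge p\cdot y$ for all bundles $y$, with equality at $y=x_i$.

**Ratio constraints.** If $d_{kj}$ and $d_{ij}$ are both positive or both negative, the inequality $\omega_kd_{kj}\le\omega_id_{ij}$ bounds a ratio of two coordinates of $\omega$. Otherwise its truth does not depend on $\omega>0$. So if a set $H$ of pairs has a supporting vector, its supporting vectors are exactly the positive solutions of a list of constraints $\omega_s\le c\,\omega_t$ with $c>0$.

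**Rounding fact.** There is a polynomial $P$ with the following property. If a rational system of linear equations and weak inequalities has encoding length at most $s$, and some point violates each constraint by at most $2^{-P(s)}$, then the system is feasible. The reason is that the least possible maximum violation is the value of a linear program, so it has polynomial encoding length [14, Chapter 10].

## 3. Proof of Theorem 1

### 3.1 A certificate for exact fairness

Efficiency and fairness need not be certified by the same multipliers. The following lemma builds separate multipliers for each possible objection.

**Lemma 4.** Let $w$ support $x$, and suppose that $r_i=w_id_i(x_i)/b_i\in[0.9,1.1]$ for all $i$. Let $0<\sigma\le1$, and let $H$ be a set of pairs supported by both $w$ and $wr^{-1-\sigma}$. If
$$\sum_{j:(k,j)\notin H}|d_{kj}|x_{kj}\le\frac{\sigma}{4K}\,d_k(x_k)\qquad\text{for every }k,\tag{1}$$
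then $x$ is $K$-fair.

*Proof.* Multiply agent $i$'s costs by $w_i/r_i$. This affects neither fairness nor (1). Put $\bar x_i=x_i/b_i$. Now $d_i(\bar x_i)=1$, the vector $r$ supports $x$, and both $r$ and $r^{-\sigma}$ support $H$.

Fix $\alpha,\beta$ as in the definition of $K$-fairness. Let $u_i=\log r_i$ and
$$A(t)=\sum_{i:u_i>t}(\beta_i-\alpha_i),\qquad E=\{t:A(t)<0\}.$$
The function $A$ is integer-valued and vanishes outside $I=[\min u,\max u]$. Let $\mu=|E|$ be the total length of $E$, and define
$$\psi(t)=t-(1+\sigma)\,|E\cap(-\infty,t]|,\qquad \omega_i=e^{\psi(u_i)},\qquad p_j=\min_i\omega_id_{ij}.$$
The slope of $\psi$ is $-\sigma$ on $E$ and $1$ elsewhere. Hence every ratio $\omega_s/\omega_t$ lies between $r_s/r_t$ and $(r_s/r_t)^{-\sigma}$. By the description through ratio constraints, $\omega$ supports $H$.

On $I$ we have $e^\psi\ge0.9^2/1.1>0.7$. Also $A\psi'\ge\sigma$ on $E$, and $A\psi'\ge0$ elsewhere. Since $\sum_i(\beta_i-\alpha_i)=0$,
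$$\sum_i(\beta_i-\alpha_i)\omega_i=\int_I A(t)\psi'(t)e^{\psi(t)}\,dt\ \ge\ 0.7\,\sigma\mu.\tag{2}$$

Next, $h_i=\omega_i/r_i$ lies in $[1-2\mu,1]$. If $x_{kj}>0$, then $r_id_{ij}\ge r_kd_{kj}$ for every $i$, so
$$\omega_kd_{kj}-\omega_id_{ij}\le(h_k-h_i)r_kd_{kj}\le2.2\,\mu|d_{kj}|.$$
Thus $\omega_kd_{kj}-p_j\le2.2\mu|d_{kj}|$ whenever $x_{kj}>0$, and the left side is zero on $H$. By (1), $p\cdot\bar x_k\ge\omega_k-0.55\,\sigma\mu/K$. Combining this with (2) gives
$$\sum_k\beta_k\,p\cdot\bar x_k\ge\sum_i\alpha_i\omega_i .$$
Any bundles with $\sum_i\alpha_iy_i/b_i=\sum_k\beta_k\bar x_k$ therefore satisfy
$$\sum_i\alpha_i\omega_i\frac{d_i(y_i)}{b_i}\ \ge\ \sum_k\beta_k\,p\cdot\bar x_k\ \ge\ \sum_i\alpha_i\omega_i\frac{d_i(x_i)}{b_i}.$$
They cannot be an improvement. ∎

### 3.2 Centering

We need a supporting vector through which all nearby supporting vectors can be partly reflected, however thin the cone of supporting vectors is.

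**Lemma 5.** Let $w$ support $H$, and let $0<\rho\le1$. One can compute in polynomial time a vector $v=\operatorname{Center}(w,H)$, with $w\le v\le(1+\rho)w$, that has the following property. Suppose $w'$ supports $H$, and $g=w'/w$ satisfies $(\max g/\min g)^\theta\le1+\rho$ for some $0<\theta\le1$. Then $v\,(w'/v)^{-\sigma}$ supports $H$, where $\sigma=\theta/(2n)$.

*Proof.* The condition that $wg$ supports $H$ is a list of constraints $g_s\le\gamma g_t$. Each has $\gamma\ge1$, because $g=\mathbf 1$ satisfies it.

Form a digraph on the agents with an arc $s\to t$ of length $\gamma$ for each constraint. Add an arc of length $1+\rho$ for every ordered pair. Let $\Gamma_{st}\in[1,1+\rho]$ be the least product of lengths along a path from $s$ to $t$, with $\Gamma_{ss}=1$. Set
$$\bar g_s=\frac1n\sum_l\Gamma_{sl},\qquad v=w\bar g.$$

Fix a constraint $(s,t,\gamma)$, and write $S=\gamma g_t/g_s\ge1$ and $\bar S=\gamma\bar g_t/\bar g_s$. The vector $g^\theta$ satisfies the inequality of every arc, so $(g_t/g_s)^\theta\le\Gamma_{ts}$. Hence $S^\theta\le\gamma\Gamma_{ts}$.

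Every term $\gamma\Gamma_{tl}-\Gamma_{sl}$ is nonnegative. Keeping only the term $l=s$, and using $\bar g_s\le2$ and Bernoulli's inequality, we get
$$\bar S\ \ge\ 1+\frac{\gamma\Gamma_{ts}-1}{2n}\ \ge\ 1+\frac{S^\theta-1}{2n}\ \ge\ S^\sigma\ \ge\ 1 .$$
So $\bar S^{1+\sigma}S^{-\sigma}\ge1$. This says that $\bar g\,(g/\bar g)^{-\sigma}$ satisfies the constraint. ∎

### 3.3 Stability of efficient allocations

**Lemma 6.** Let $w$ support $x$ and let $w'$ support $x'$. Put
$$\Delta_i=w_i\big(d_i(x_i')-d_i(x_i)\big),\qquad \Delta=\sum_i\max(\Delta_i,0).$$
Among allocations with the same cost vector as $x'$, let $z$ minimize $\sum_{i,j}w_i|d_{ij}|\,|z_{ij}-x_{ij}|$. Then $w'$ supports $z$, and
$$\sum_jw_k|d_{kj}|\,|z_{kj}-x_{kj}|\le2\Delta\qquad\text{for every }k.$$

*Proof.* The first claim holds because $\sum_iw_i'd_i(z_i)=\Phi(w')$.

For every holder $i$ of item $j$ in $x$ or $z$, the cost $d_{ij}$ has the sign of $\min_l d_{lj}$. Items for which this sign is zero contribute nothing. For every other item, decompose the change from $x$ to $z$ into transfers. Each transfer moves an amount $\xi>0$ from an agent $k$ with $z_{kj}<x_{kj}$ to an agent $i$ with $z_{ij}>x_{ij}$.

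A transfer lowers the cost of one agent $s$ and raises that of the other agent $t$. Here $(s,t)=(k,i)$ if the sign is positive, and $(s,t)=(i,k)$ if it is negative. Draw an arc $s\to t$, and put $a^-=w_s|d_{sj}|\xi$ and $a^+=w_t|d_{tj}|\xi$.

Let $g=w'/w$. For either sign, the support inequalities $w_kd_{kj}\le w_id_{ij}$ and $w_i'd_{ij}\le w_k'd_{kj}$ give
$$a^-\le a^+,\qquad g_ta^+\le g_sa^-.$$
In particular $g_t\le g_s$. On a directed cycle, $g$ would be constant and every arc would have $a^+=a^-$. We could then shrink the transfers on the cycle so that all these values drop by the same small amount. This preserves every agent's cost and contradicts the choice of $z$. So the digraph is acyclic.

Take a topological order. No arc leaves a suffix $U$ of this order, so
$$\Delta\ge\sum_{i\in U}\Delta_i=\sum_{\text{arcs inside }U}(a^+-a^-)+\sum_{\text{arcs entering }U}a^+\ \ge\sum_{\text{arcs entering }U}a^+.$$
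The arcs into $k$ enter the suffix starting at $k$. The arcs out of $k$ enter the suffix starting just after $k$. The quantity to be bounded is the sum of $a^+$ over the former arcs and of $a^-$ over the latter, so it is at most $2\Delta$. ∎

### 3.4 The algorithm

For $v>0$, the minimax theorem gives
$$\lambda(v):=\min_x\max_i\frac{v_id_i(x_i)}{b_i}=\max_{\omega\ge0,\ \omega\ne0}\frac{\Phi(\omega)}{\sum_ib_i\omega_i/v_i}.\tag{3}$$
Since the instance is negative, $\lambda=\lambda(v)>0$.

The procedure $\operatorname{Solve}(v)$ returns a pair $(x,w)$. The allocation $x$ comes from a basic optimal solution of the linear program on the left of (3). The vector $w$ comes from a vertex minimizing $\sum_ib_iw_i/v_i$ over the pointed polyhedron
$$\mathcal P=\Big\{(w,p):\ w\ge0,\ \ p_j\le w_id_{ij}\ \ \forall i,j,\ \ \sum_jp_j=1\Big\}.$$

By (3), this minimum is $1/\lambda$ and $\Phi(w)=1$. A zero coordinate would force $\Phi(w)\le0$, so $w>0$. Moreover,
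$$1=\Phi(w)\le\sum_iw_id_i(x_i)\le\lambda\sum_ib_iw_i/v_i=1 .$$
Hence $w$ supports $x$, and
$$v_id_i(x_i)=\lambda b_i,\qquad r_i:=\frac{w_id_i(x_i)}{b_i}=\frac{\lambda w_i}{v_i},\qquad\sum_ib_ir_i=1.\tag{4}$$

Set
$$\ell=\lceil\sqrt\kappa\rceil\ge2,\qquad \varepsilon=\min\Big\{\varepsilon_0,\frac1{320Knm\kappa\ell}\Big\},\qquad\rho=\frac{\varepsilon}{\ell}.$$
Call $(x,w)$ *balanced* if $|r_i-1|\le\varepsilon$ for all $i$.

> **Algorithm.** Start with $(x,w)=\operatorname{Solve}(\mathbf 1)$ and repeat:
>
> 1. Let $H=\{(k,j):w_k|d_{kj}|x_{kj}>6\varepsilon\}$.
> 2. Let $v=\operatorname{Center}(w,H)$ and $(x',w')=\operatorname{Solve}(v)$.
> 3. If both $(x,w)$ and $(x',w')$ are balanced, output the allocation $z$ of Lemma 6 and stop.
> 4. Otherwise replace $(x,w)$ by $(x',w')$.

In a given iteration, write $\bar g=v/w\in[1,1+\rho]^n$ and $\lambda=\lambda(v)$. Let $r$ and $r'$ be the vectors from (4) for the old and new pair. Taking $\omega=w$ on the right of (3), and the old allocation on the left, gives
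$$1\le\Big(\sum_ib_i/\bar g_i\Big)^{-1}\le\lambda\le\max_i\bar g_ir_i.\tag{5}$$

**Correctness.** Suppose the algorithm stops. The output $z$ is supported by $w'$ and has the cost vector of $x'$. This proves claims 1 and 3 of the theorem. For claim 2 we check the hypotheses of Lemma 4 for $(z,w')$.

By (4), $w_id_i(x_i')=\lambda b_i/\bar g_i$. By (5),
$$\Delta_i\le b_i\big((1+\rho)(1+\varepsilon)-(1-\varepsilon)\big)\le3\varepsilon b_i.$$
So the bound in Lemma 6 is at most $6\varepsilon$. It follows that $z_{kj}>0$ for all $(k,j)\in H$, and hence $w'$ supports $H$. It also follows that
$$\sum_{j:(k,j)\notin H}w_k|d_{kj}|z_{kj}\le6m\varepsilon+6\varepsilon\le12m\varepsilon .$$
On the other hand, $w_kd_k(z_k)\ge b_k/(1+\rho)$. The ratio of these two quantities is at most $13m\kappa\varepsilon\le1/(24Kn\ell)$. This is (1) with $\sigma=1/(6n\ell)$.

Finally, $g=w'/w=r'\bar g/\lambda$, so
$$\log\frac{\max g}{\min g}\le\rho+\log\frac{1+\varepsilon}{1-\varepsilon}\le2.6\,\varepsilon .$$
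For $\theta=1/(3\ell)$ we have $2.6\,\varepsilon\theta\le0.9\rho\le\log(1+\rho)$. By Lemma 5, $v(w'/v)^{-\sigma}$ supports $H$. By (4), this vector is proportional to $w'(r')^{-1-\sigma}$. Lemma 4 now shows that $z$ is $K$-fair.

**Number of iterations.** Let $N(x)=\sum_ib_i\log(d_i(x_i)/b_i)$. Since $d_i(x_i')/d_i(x_i)=\lambda/(\bar g_ir_i)$, (5) gives
$$N(x')-N(x)\ge-\sum_ib_i\log r_i+\Big[\sum_ib_i\log\frac1{\bar g_i}-\log\sum_i\frac{b_i}{\bar g_i}\Big].$$
Hoeffding's lemma states that $\log\mathbb Ee^X\le\mathbb EX+\rho^2/8$ when $X$ takes values in an interval of length $\rho$. So the bracket is at least $-\rho^2/8\ge-\varepsilon^2/(8\kappa)$.

The first term equals $\sum_ib_i(r_i-1-\log r_i)$. It is always nonnegative, and it is at least $\varepsilon^2/(3\kappa)$ if $(x,w)$ is not balanced. Until the algorithm stops, one of any two consecutive pairs is not balanced. So every two iterations increase $N$ by at least $\varepsilon^2/(12\kappa)$.

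Initially $N=\log\lambda(\mathbf 1)$, and $\lambda(\mathbf 1)$ is a positive rational of polynomial encoding length. By Jensen's inequality, $N\le\log\sum_{i,j}|d_{ij}|$ throughout. The number of iterations is therefore at most $\kappa/\varepsilon^2$ times a polynomial in the input length.

**Encoding lengths.** Every $w$ comes from a vertex of the fixed polyhedron $\mathcal P$. The vector $v$ depends only on $w$, the set $H$ and the input. The allocation $x'$ comes from a basic solution of a linear program determined by $v$. So encoding lengths do not accumulate. The output $z$ is found by one more linear program. This proves Theorem 1. ∎

## 4. Proof of Theorem 2

Membership in CLS is known [4,8]. Notation in this section is independent of Section 3. We reduce from the following problem, which is CLS-complete by Fearnley, Goldberg, Hollender and Savani [9].

> **Quadratic KKT.** Given a symmetric rational $n\times n$ matrix $Q$, a rational vector $c$, and $\varepsilon\in(0,1]$ in binary, find $\xi\in[-1,1]^n$ such that $(Q\xi+c)_i\le\varepsilon$ whenever $\xi_i<1$, and $(Q\xi+c)_i\ge-\varepsilon$ whenever $\xi_i>-1$.

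The usual box $[0,1]^n$ is equivalent by an affine substitution. By scaling, we assume $|Q_{ij}|\le1$.

### 4.1 Force systems and equal-income markets

A *force system* has finitely many nodes. Node $v$ has a positive integer *mass* $W_v$ and a rational *load* $a_v$, with $\sum_va_v=0$. The positions $z_v\in\mathbb R$ must satisfy a constraint
$$z_u-z_v\le C_{vu}$$
for each ordered pair of distinct nodes, where $C_{vu}\in(0,64]$ is rational.

This constraint has a multiplier $\gamma_{vu}\ge0$, which must vanish if the constraint is slack. It exerts force $-\gamma_{vu}$ on $u$ and $+\gamma_{vu}$ on $v$. Node $v$ also feels the force $W_vz_v+a_v$. A *rest point* is a feasible $z$, with multipliers, at which the total force on every node is zero.

The next lemma adapts the market construction of [12].

**Lemma 7.** If the masses are written in unary, finding a rest point reduces in polynomial time to finding a CEEI.

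*Proof.* Let $t>0$ be a sufficiently small rational. All requirements on $t$ below can be met with polynomially many bits.

For each node $v$, create a chore consisting of $S_v=W_v+ta_v>0$ hours of work. Also create $W_v$ identical agents of type $v$, each of whom must earn $1$. For type $v$, an hour of chore $v$ costs $1$, and an hour of chore $u\ne v$ costs $1+tC_{vu}$.

In a CEEI, let $\pi_v>0$ be the hourly wage of chore $v$. Let $f_{vu}$ be the total earnings of type $v$ from chore $u$. Agents work only on chores that maximize wage per unit cost.

Every chore is done by someone, so any two wages are within a factor $1+64t$. Also $\sum_vS_v\pi_v=\sum_vW_v=\sum_vS_v$. Hence $z_v=(\pi_v-1)/t$ lies in $[-64,64]$. Counting money gives
$$\sum_{u\ne v}(f_{uv}-f_{vu})=S_v\pi_v-W_v=t\,(W_vz_v+a_v+ta_vz_v).\tag{6}$$

If $f_{vu}>0$ with $u\ne v$, then $\pi_u>\pi_v$. Fix $v$ and let $X=\{u:\pi_u>\pi_v\}$. Types in $X$ work only on chores in $X$. So the earnings of type $v$ from chores other than its own are at most $\sum_{u\in X}(S_u\pi_u-W_u)$. By (6), this is less than $1$ for small $t$.

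Thus every type does some of its own chore. Therefore $\pi_u\le(1+tC_{vu})\pi_v$, that is,
$$z_u-z_v\le C_{vu}+tC_{vu}z_v,\qquad\text{with equality if }f_{vu}>0.\tag{7}$$

Consider the linear system describing rest points in which the constraints with $f_{vu}>0$ are tight and all other multipliers vanish. Its encoding length is bounded independently of $t$. By (6) and (7), the point $(z,f/t)$ violates it by at most $64t\max(64,\max_v|a_v|)$. By the rounding fact, the system is feasible for small $t$, and linear programming finds a solution. ∎

It remains to encode Quadratic KKT in a force system with polynomially bounded masses.

### 4.2 Springs

Fix a depth $L\ge1$. A *spring* has two terminals $0^+,0^-$, a range $R>0$, a stiffness $J\ge2$ and a flag $\chi\in\{0,1\}$. Write $s_k=R2^{-k}$ and $J_k=J+\chi k$.

For $k=1,\dots,L$, the spring has two internal nodes $k^\pm$, with loads $\mp J_{k-1}s_k$. The level-$k$ constraints are
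$$z_u-z_{k^+}\le s_k,\qquad z_{k^-}-z_u\le s_k\qquad\text{for both }u\in\{(k-1)^+,(k-1)^-\}.$$
There is also a *stopper* constraint $z_{L^+}-z_{L^-}\le4s_L$.

Let $h_k=(z_{k^+}-z_{k^-})/2$. The constraints imply $|h_{k-1}|\le h_k+s_k$. Hence
$$-s_k\le h_k\le s_k+s_L\qquad(1\le k\le L).$$
They also imply $z_{k^+}\ge z_u-R$ and $z_{k^-}\le z_u+R$ for either terminal $u$. So every internal node is within $3R$ of each terminal.

The *ideal positions* $\hat z$ agree with $z$ at the terminals and satisfy
$$\hat z_{k^+}=\max(\hat z_{(k-1)^+},\hat z_{(k-1)^-})-s_k,\qquad \hat z_{k^-}=\min(\hat z_{(k-1)^+},\hat z_{(k-1)^-})+s_k .$$
The two ideal positions at each level have the same mean as the terminals.

**Lemma 8.** Consider a spring at a rest point, with $|h_0|\le R$. Write the total force on $k^\pm$, excluding its load and the constraints of this spring, as $\pm\chi h_k+e_k^\pm$. Put
$$e=\sum_{k=1}^L(|e_k^+|+|e_k^-|),\qquad E=3e+4J_Ls_L .$$
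Then:

- (a) the spring's force on the terminal $0^\pm$ is within $E$ of $\mp Jh_0$;
- (b) every internal node is within $2LE/J$ of its ideal position.

*Proof.* Let $T_k^\pm\ge0$ be the sum of the multipliers of the two level-$k$ constraints involving $k^\pm$. Let $\tau$ be the multiplier of the stopper. Let $F_k^\pm$ be the force on $k^\pm$ from the level-$(k+1)$ constraints, with $F_L^\pm=\mp\tau$. Force balance at $k^\pm$ reads
$$T_k^\pm=J_{k-1}s_k-\chi h_k\mp F_k^\pm\mp e_k^\pm.\tag{8}$$

Define the gaps
$$g_k^+=z_{k^+}+s_k-\max_uz_u,\qquad g_k^-=\min_uz_u+s_k-z_{k^-},$$
where $u$ ranges over level $k-1$. They are nonnegative, and
$$h_k+s_k=|h_{k-1}|+(g_k^++g_k^-)/2.\tag{9}$$
Call level $k$ *loose* if one of its gaps is positive. At a loose level, one of $T_k^+,T_k^-$ is zero.

*Step 1: $\tau\le e$.* Suppose $\tau>0$, so that $h_L=2s_L$. If $h_l=s_l+s_L$ and level $l$ is not loose, then (9) gives $|h_{l-1}|=s_{l-1}+s_L$. For $l=1$ this contradicts $|h_0|\le R$. For $l>1$ it forces $h_{l-1}=s_{l-1}+s_L$, because $h_{l-1}\ge-s_{l-1}$.

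So there is a loose level $k$ with $h_l=s_l+s_L>0$ for all $l\ge k$. For $k\le l<L$ we then have $F_l^\pm=\mp T_{l+1}^\pm$. Also $J_{l-1}s_l\ge\chi h_l$, since $J\ge2$. Summing (8) over $l\ge k$ gives $T_k^\pm\ge\tau-e$ for both signs. One of the two is zero, so $\tau\le e$.

*Step 2: errors only add.* Define
$$D_k=|F_k^++J_kh_k|+|F_k^--J_kh_k|.$$
By Step 1, $D_L\le2e+4J_Ls_L$. Fix $k\ge1$, and put $A=J_{k-1}(h_k+s_k)$ and $B=J_{k-1}|h_{k-1}|$. By (9), $A\ge B\ge0$. We claim that
$$D_{k-1}\ \le\ |T_k^+-B|+|T_k^--B|\ \le\ |T_k^+-A|+|T_k^--A|\ \le\ D_k+|e_k^+|+|e_k^-|.\tag{10}$$

For the first inequality, suppose $h_{k-1}\ne0$. Then the higher node of level $k-1$ receives force $-T_k^+$ and the lower one receives $+T_k^-$, so equality holds. If $h_{k-1}=0$, then $B=0$ and $D_{k-1}\le T_k^++T_k^-$.

The second inequality is trivial if $A=B$. Otherwise the level is loose, so one of $T_k^\pm$ is zero. Replacing $A$ by $B$ lowers that term by $A-B$ and raises the other term by at most $A-B$.

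The third inequality follows from (8) and $J_k=J_{k-1}+\chi$.

By downward induction on $k$, every quantity in (10) is at most $E$. In particular $D_0\le E$, which proves (a).

At a loose level, one of $T_k^\pm$ is zero, so $A\le E$. By (9), every gap is then at most $2E/J$. Since $\max$ and $\min$ are 1-Lipschitz in the sup norm, (b) follows by induction on the level. ∎

### 4.3 The construction

Set
$$V=24L^2,\qquad U=24nV^2,\qquad\nu=16U2^{-L}.$$
Choose the least $L\ge1$ with $U\nu\le\varepsilon$. Then $L=O(\log(2n/\varepsilon))$.

**Main nodes.** For each $i\in[n]$ there are nodes $i$ and $\bar i$, called mirrors of each other. Both have mass $(2n-1)U$. Their loads are $c_i$ and $-c_i$. Impose the *box constraints* $|z_i-z_{\bar i}|\le2$. For all other pairs of main nodes, impose the *guard constraints* $|z_p-z_q|\le3$.

**Primary springs.** Let $\tilde Q=Q+UI$. For all $i,j\in[n]$, define
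$$M_{ij}=M_{\bar i\bar j}=U+\tilde Q_{ij}/2,\qquad M_{i\bar j}=M_{\bar ij}=U-\tilde Q_{ij}/2 .$$
The matrix $M$ is symmetric. Its rows sum to $2nU$, and its off-diagonal entries lie in $[U/4,2U]$.

For every ordered pair $(p,q)$ of distinct main nodes, add a spring with terminals $p,q$ and parameters $R=2$, $J=M_{pq}$, $\chi=0$. Its internal nodes are called *primary nodes* and have mass $V$. The mirror of node $k^\pm$ in spring $(p,q)$ is node $k^\mp$ in spring $(\bar p,\bar q)$.

**Secondary springs.** For every mirror pair $\{v,\bar v\}$ of primary nodes, add one spring with terminals $v,\bar v$ and parameters $R=8$, $J=V$, $\chi=1$. Its internal nodes have mass $1$.

The loads sum to zero. The number of nodes and all masses are polynomially bounded.

At any feasible point, primary nodes are within $6$ of their terminals. So the terminals of a secondary spring are within $15$ of each other, and every spring has $|h_0|\le R$. Every node is within $30$ of a main node, so all distances are at most $63$. Set $C_{vu}=64$ for all remaining ordered pairs; these constraints are never tight.

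Finally, every spring satisfies $4J_Ls_L\le\nu$.

### 4.4 Every rest point solves the quadratic problem

Fix a rest point, and write $z_i=\alpha_i+\xi_i$ and $z_{\bar i}=\alpha_i-\xi_i$. The box constraints give $\xi\in[-1,1]^n$. We measure the failure of mirror symmetry by
$$\alpha=\max_i|\alpha_i|,\qquad\beta=\max_{v\text{ primary}}|z_v+z_{\bar v}|/2 .$$
The springs are accurate when this failure is small, and accurate springs make it smaller still. The next three steps make this precise.

**Step 1: secondary springs cancel the masses of primary nodes.** In a secondary spring, node $k^\pm$ has mass $1$. So $e_k^\pm$ equals the mean position of level $k$. By Lemma 8(b), $|e_k^\pm|\le\beta+2LE/V$. Hence
$$E\le6L\beta+12L^2E/V+\nu=6L\beta+E/2+\nu,$$
and so $E\le12L\beta+2\nu$.

Now add the mass force $Vz_v$ on a primary node $v$ to the force from its secondary spring. By Lemma 8(a), the sum is within $E$ of $V(z_v+z_{\bar v})/2$. Its absolute value is therefore at most $2V\beta+2\nu$.

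**Step 2: primary springs are accurate.** By Step 1, a primary spring has $e\le4L(V\beta+\nu)$. Hence
$$E\le12LV(\beta+\nu).$$
Since $J\ge U/4$, Lemma 8(b) puts each primary node within $4V^2(\beta+\nu)/U\le(\beta+\nu)/2$ of its ideal position.

Negating both terminal positions of a spring negates its ideal positions and exchanges the labels $+$ and $-$. Ideal positions are also 1-Lipschitz in the terminal positions. So $|\hat z_v+\hat z_{\bar v}|\le2\alpha$ for every primary node $v$. Consequently
$$\beta\le\alpha+(\beta+\nu)/2,\qquad\text{that is,}\qquad\beta+\nu\le2(\alpha+\nu).$$
Every primary spring thus has $E\le V^2(\alpha+\nu)$.

**Step 3: the main nodes restore symmetry.** Each main node $p$ is a terminal of fewer than $4n$ springs. Their total force on $p$ is within
$$\mathcal E=4nV^2(\alpha+\nu)$$
of $-\sum_qM_{pq}(z_p-z_q)$.

Let $\Sigma=\sum_j\alpha_j$. Let $N_i$ be the force of the box constraints on $i$, so that their force on $\bar i$ is $-N_i$. Let $G_p$ be the total force of the guard constraints on $p$. Substituting the definition of $M$ into the force balance at $i$ and at $\bar i$ gives
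$$\begin{aligned}
\big|-U\alpha_i+2U\Sigma+(Q\xi+c)_i+N_i+G_i\big|&\le\mathcal E,\\
\big|-U\alpha_i+2U\Sigma-(Q\xi+c)_i-N_i+G_{\bar i}\big|&\le\mathcal E.
\end{aligned}\tag{11}$$
Averaging the two expressions,
$$\big|-U\alpha_i+2U\Sigma+(G_i+G_{\bar i})/2\big|\le\mathcal E.\tag{12}$$

The guard forces sum to zero. Summing (12) over $i$ therefore gives $(2n-1)U|\Sigma|\le n\mathcal E$, so $U|\Sigma|\le\mathcal E$.

Choose $i$ with $\alpha_i$ largest. No main node lies more than $2$ above $i$ or $\bar i$, so $G_i,G_{\bar i}\le0$. Then (12) gives $U\alpha_i\le3\mathcal E$. The symmetric argument applies to the smallest $\alpha_i$. Hence
$$U\alpha\le3\mathcal E=\tfrac U2(\alpha+\nu).$$
So $\alpha\le\nu$ and $\mathcal E\le U\nu\le\varepsilon$.

**Conclusion.** Main nodes are now within $2+2\nu<3$ of each other, so all guard forces vanish. Taking half the difference of the expressions in (11) gives
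$$|(Q\xi+c)_i+N_i|\le\varepsilon .$$
We have $N_i\ge0$ unless $\xi_i=1$, and $N_i\le0$ unless $\xi_i=-1$. Thus $\xi$ solves Quadratic KKT. With Lemma 7, this proves Theorem 2. ∎

## 5. Proof of Theorem 3

EF and PO can be checked in polynomial time by linear programming, and every CE satisfies both. So the problem is in CLS by [4,8].

For hardness, take a CEEI instance and scale its costs to integers in $[1,D]$. We use unnormalized weights, and give each original agent weight $1$.

For each pair $(k,j)$, add a *probe* agent of weight $\delta$, where $0<\delta\le1/(4nm^2D)$. The probe has the costs of agent $k$, except that chore $j$ costs her $(1-\delta)d_{kj}$.

Let $x$ be an EF and PO allocation of the enlarged instance. For original agents, put $c_i=d_i(x_i)\le mD$.

**Probes hold little.** Probe $(k,j)$ does not envy $k$, so her cost is at most $\delta c_k$. All her unit costs are at least $1/2$. So the probes together hold at most $\zeta=2\delta nm^2D\le1/2$ units of chores.

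Hence some original agent $k$ has $c_k\ge1/(2n)$. Envy-freeness gives $c_k\le d_k(x_i)\le Dc_i$ for each original agent $i$. We may therefore define, over the original agents,
$$w_i=1/c_i\le2nD,\qquad p_j=\min_iw_id_{ij}\le2nD^2,\qquad f_{ij}=p_jx_{ij}.$$

**Probes enforce the equilibrium conditions.** Let $H$ be the set of pairs $(k,j)$ with $k$ original and $x_{kj}>0$. Every chore occurs in some pair of $H$.

If $(k,j)\in H$, then probe $(k,j)$ holds only chore $j$. To see this, suppose she holds some chore $l\ne j$. For small $s>0$, she could give $s/d_{kl}$ of chore $l$ to $k$ in exchange for $s/d_{kj}$ of chore $j$. Agent $k$ would be indifferent and the probe would save $\delta s$, contradicting PO.

Write the amount she holds as $\delta y$. She does not envy $k$, and no original agent $i$ envies her. Thus
$$(1-\delta)d_{kj}y\le c_k,\qquad c_i\le d_{ij}y .$$
It follows that $(1-\delta)w_kd_{kj}\le p_j\le w_kd_{kj}$ for all $(k,j)\in H$.

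**Rounding.** Consider the following linear system over the original agents:
$$\begin{gathered}
w,p,f\ge0,\qquad p_j\le w_id_{ij},\qquad\sum_jf_{ij}=1,\qquad\sum_if_{ij}=p_j,\\
p_j=w_id_{ij}\ \text{ on }H,\qquad f_{ij}=0\ \text{ off }H .
\end{gathered}$$
Our point violates it by at most $2nD^2\zeta$. Its encoding length is bounded independently of $\delta$. By the rounding fact, a sufficiently small $\delta$ of polynomial encoding length guarantees that the system is feasible. We solve it by linear programming.

In any solution some price is positive, so $w>0$. Every chore occurs in $H$, so $p>0$. The allocation with entries $f_{ij}/p_j$ is supported by $w$, and every agent earns $1$. It is a CEEI of the original instance. Theorem 2 completes the proof. ∎

## 6. Concluding remarks

Theorem 3 shows that the dependence on $\kappa$ in Theorem 1 cannot be made polylogarithmic unless $\mathrm{CLS}=\mathrm{FP}$. Under the same assumption, Theorem 2 shows that the incomes in claim 3 of Theorem 1 cannot be made exactly equal in polynomial time. The algorithm is weakly polynomial, and its exponents have not been optimized. Whether a strongly polynomial algorithm exists remains open.
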